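\documentclass{amsart}
\usepackage[margin=110pt]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{palatino}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\red}{red}

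\title{Rigidity in Arithmetic Jet Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip 15pt

\begin{abstract}
We prove an analogue of the Zilber dichotomy for arithmetic differential equations of finite order. Unlike the theorem for ordinary differential equations, it has no isotrivial case: every irreducible $\delta$-subvariety of the set of solutions is defined over the algebraic closure of the field generated by its generic point. We deduce a Manin--Mumford theorem for arbitrary systems of arithmetic differential equations, the commutativity of connected $\delta$-algebraic groups, and an analogue of Cassidy's theorem on simple groups. There is no restriction on the prime or on the ramification of the base, and the residue field is any algebraically closed field.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the structure of the sets of solutions of arithmetic differential equations. These equations were introduced by Buium \cite{bui95}, who replaced the derivative by a $\pi$-derivation $\delta$ in order to bring the methods of differential algebraic geometry to number theory. They have been applied to torsion points on curves \cite{bui96}, to Heegner points \cite{BP}, to the Mordell--Lang and Zilber--Pink conjectures \cite{DP}, \cite{DS}, and to crystalline cohomology \cite{BoSa}, \cite{GPS}. Bertapelle, Previato and Saha \cite{BPS} described the arithmetic jet spaces over an arbitrary prolongation sequence by means of Witt vectors, and compared their special fibers with the Greenberg transform.

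Over function fields the diophantine applications are explained by one structure theorem, the Zilber dichotomy of Hrushovski and Sokolovi\'c; see \cite{hru96}, \cite{PZ}. Roughly speaking, the set of solutions of a differential equation of finite order is either related to an algebraic variety over the field of constants, or it is \emph{one-based}. The latter means that each of its subvarieties is determined, up to finitely many choices, by a generic point. In a one-based group all subvarieties are cosets \cite{HP}, which is the source of theorems of Mordell--Lang type. The first alternative accounts for the isotrivial exceptions to those theorems.

We show that for arithmetic differential equations only the second alternative occurs.

Let us fix notation. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field $\FF_q$. Let $k\supset\FF_q$ be algebraically closed and let $R=W(k)$ be the ring of $\pi$-typical Witt vectors. It has a Frobenius automorphism $\phi$ and a $\pi$-derivation $\delta a=(\phi(a)-a^q)/\pi$. Let $X$ be a smooth $\pi$-formal scheme of relative dimension $d$ over $R$. A \emph{$\delta$-function} of order $n$ is a function on an open part of the jet space $J^nX$. In local coordinates $t$ it is a restricted power series in $\delta t,\dots,\delta^nt$ whose coefficients are functions on $X$. The solutions of a system of equations $f=0$ form a closed subset of the $k$-scheme
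\[
\bX=\varprojlim_n\, J^nX\otimes_Rk,
\]
whose $k$-points are the $R$-points of $X$. We call the irreducible components of such subsets \emph{$\delta$-varieties}. A point is \emph{$\delta$-algebraic} over $R$ if it solves $d$ equations with coefficients in $R$ whose Jacobian with respect to the highest derivatives does not vanish there. On affine space this holds as soon as each coordinate satisfies some non-zero equation in one unknown.

Our main result is Theorem \ref{t.main}:

\smallskip
\emph{Let $k'\supset k$ be algebraically closed and let $V\subset\bX_{k'}$ be a $\delta$-variety, given by equations with coefficients in $W(k')$. If the generic point $x$ of $V$ is $\delta$-algebraic over $R$, then $V$ is defined over the algebraic closure of $k(x)$.}
\smallskip

\noindent
Here $k(x)$ is the residue field of the image of $x$ in $\bX$. We draw three consequences.

\begin{itemize}
\item[i)] A connected $\delta$-algebraic subgroup of a smooth group is commutative, and any system of arithmetic differential equations cuts out in it a union of cosets, one for each irreducible component (Theorem \ref{t.group}).
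\item[ii)] A Zariski dense group of $R$-points of a simple algebraic group either has compact closure or satisfies no non-zero arithmetic differential equation (Theorem \ref{t.simple}). This is an analogue of a theorem of Cassidy \cite{cas}.
\item[iii)] Let $G$ be a semi-abelian formal scheme over $R$. The torsion points of $G(R)$ which solve a given system of arithmetic differential equations form a finite union of cosets. These cosets come from semi-abelian subvarieties of the \emph{special fiber} of $G$, which need not lift to $R$. Moreover, a torsion point which solves the system modulo a large enough power of $\pi$ solves it exactly (Theorem \ref{t.mm}).
\end{itemize}

For algebraic equations of order zero, iii) is the unramified part of the Manin--Mumford conjecture, proved by Raynaud for abelian varieties \cite{ray}, and of the Tate--Voloch conjecture; for the latter see \cite{buiT}, \cite{sca98}. Equations which are polynomial in $x,\delta x,\dots,\delta^nx$ are difference equations. For these one has the dichotomy of Chatzidakis and Hrushovski \cite{CH}, in which the fixed field is the exceptional case, and its application to torsion points \cite{hru01}. The basic equations of Buium's theory, the $\delta$-characters and the $\delta$-modular forms, are not polynomial. Analytic difference equations over Witt vectors were studied by Scanlon \cite{sca06}, in connection with canonical lifts, and by Rideau \cite{rid}. We do not know of an earlier dichotomy theorem for them.

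The idea of the proof is due to Pillay and Ziegler \cite{PZ}, who followed Campana and Fujiki: a subvariety is determined by its infinitesimal neighborhoods at one point, and these are submodules of fixed difference modules. We add two things. The first is a description of the completed local ring of a convergent system at a generic solution (Proposition \ref{p.local}). It takes the place of elimination theory, which is not available here. The second is to measure families in the scheme $\bX$. The difference modules are then isocrystals, and by the Dieudonn\'e--Manin theorem their submodules do not move when the residue field grows. This is why no exceptional case appears. The passage from the main theorem to groups is modelled on \cite{HP}.

We do not classify the $\delta$-algebraic varieties. In particular we do not prove the other half of Zilber's trichotomy, which would produce a group from a non-trivial relation among three solutions. Our results give no explicit bounds.

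\section{Arithmetic differential equations}

The letters $k,k_1,k',k'',\kappa$ always denote algebraically closed fields containing $\FF_q$, and all of them contain $k$. We write $R_\kappa=W(\kappa)$ and $K_\kappa=R_\kappa[1/\pi]$, and we omit the subscript when $\kappa=k$. Thus $R_\kappa$ is a complete discrete valuation ring of characteristic zero with uniformizer $\pi$, and $\phi$ is an automorphism of it which fixes $\cO$. Formal schemes are $\pi$-adic and of finite type.

\subsection{$\delta$-functions}\label{s.delta}
Let $X$ be a smooth formal scheme of relative dimension $d$ over $R$, with special fiber $\ov X$. Let $J^nX$ be its formal jet spaces with respect to the constant prolongation sequence $(R,\delta)$. Their formation commutes with products and with the base changes $R\to R_\kappa$. For an affine open $U\subset X$ put
\[
\cO^n(U)=\cO(J^nU),\qquad \cO^\infty(U)=\bigcup_n\cO^n(U).
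\]
A subscript $K$ means that $\pi$ has been inverted. We also call the elements of $\cO^\infty(U)_K$ $\delta$-functions. There are operators $\delta,\phi\colon\cO^n(U)\to\cO^{n+1}(U)$. A point $x\in U(R_\kappa)$ extends uniquely to a homomorphism $\cO^\infty(U)\to R_\kappa$, $f\mapsto f(x)$, which commutes with $\delta$, and hence with $\phi$.

By a \emph{chart} we mean a connected affine open $U$ with \'etale coordinates $t=(t_1,\dots,t_d)$. For a chart one has
\begin{equation}\label{e.chart}
\cO^n(U)=\cO(U)\langle t',\dots,t^{(n)}\rangle,\qquad t^{(i)}=\delta^it,
\end{equation}
where the brackets denote restricted power series; see \cite[\S1]{bui95} or \cite[\S 3.4]{BPS}. The difference $\phi^i(t_j)-\pi^it_j^{(i)}$ is a polynomial in $t_j,\dots,t_j^{(i-1)}$. Hence the functions $\phi^i(t_j)$ with $i\le n$ are \'etale coordinates on the generic fiber of $J^nU$. Let $\partial_{ij}$ be the corresponding partial derivatives. They are derivations of $\cO^\infty(U)_K$, and on $\cO^n(U)_K$ we have $\partial_{nj}=\pi^{-n}\partial/\partial t_j^{(n)}$.

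For $x\in U(R_\kappa)$ put $T_{ij}=\phi^i(t_j-t_j(x))$. The completion of the Noetherian ring $\cO^n(U_{R_\kappa})_K$ at the kernel of evaluation at $x$ is
\[
P_n=K_\kappa[[T_{ij}:0\le i\le n,\ 1\le j\le d]].
\]
So every $\delta$-function defined on an open neighborhood of $x$ in $X_{R_\kappa}$ has a \emph{Taylor series} in $P=\bigcup_nP_n$. Taylor expansion commutes with $\phi$, where $\phi$ acts on $P$ through its action on the coefficients and by $T_{ij}\mapsto T_{i+1,j}$.

\subsection{The Greenberg space}
Put $X_n=J^nX\otimes_Rk$ and $\bX=\varprojlim X_n$. The transition maps are affine, so $\bX$ is a $k$-scheme. We write $\red\colon\bX\to X_0=\ov X$ for the projection. For an open $U\subset X$ we have $\bU=\red^{-1}(\ov U)$. The adjunction between jets and Witt vectors \cite[\S 2.4]{BPS} gives
\begin{equation}\label{e.points}
X_n(\kappa)=X(R_\kappa/\pi^{n+1}),\qquad \bX(\kappa)=X(R_\kappa).
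\end{equation}
The relation of $\bX$ to the Greenberg transform is the subject of \cite[\S4]{BPS}; we need only \eqref{e.points}.

We say that $f\in\cO^\infty(U)_K$ \emph{vanishes} at a point of the scheme $\bU$ if $f(x)=0$ in $K_\kappa$ for a geometric point $x\in\bU(\kappa)$ above it. We say that $f$ vanishes on a subset $S\subset\bX$ if it vanishes at all points of $S\cap\bU$.

\begin{lemma}\label{l.closed}
For $f\in\cO^\infty(U)$ and $m\geq1$, the conditions $f(x)\equiv0 \bmod \pi^m$ and $f(x)=0$ define closed subsets of $\bU$.
\end{lemma}
\begin{proof}
If $a\in R_\kappa$ has valuation $v\ge1$, then $\delta a$ has valuation $v-1$. So the first condition says that the reductions of $f,\delta f,\dots,\delta^{m-1}f$, which are regular functions on $\bU$, are zero at $x$. The second is the conjunction of the first over all $m$.
\end{proof}

A closed subset of $\bX$ is \emph{$\delta$-closed} if, on each member of some affine open covering of $X$, it is the set of common zeros of a family of $\delta$-functions. A \emph{$\delta$-variety} is an irreducible component of a $\delta$-closed subset. These notions apply to $\bX_{k'}$, which is the space attached to $X_{R_{k'}}$. In that case the equations have coefficients in $R_{k'}$.

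Closed subsets are given the reduced structure. An irreducible closed subset stays irreducible after extension of the ground field, because our fields are algebraically closed. Let $V\subset\bX_{k'}$ be irreducible and closed, and let $k\subset k_1\subset k'$. We denote by $V^{k_1}$ the base change to $k'$ of the closure of the image of $V$ in $\bX_{k_1}$. It is irreducible, and it is the smallest closed subset defined over $k_1$ which contains $V$. There is a smallest algebraically closed field $k_V$ between $k$ and $k'$ over which $V$ is defined, and it does not change when $k'$ is enlarged. This follows from the corresponding fact for subspaces of a vector space, applied to the ideal of $V$.

\subsection{$\delta$-algebraic points}
A point $x\in\bX(\kappa)$ is \emph{$\delta$-algebraic} over $R$ if there are a chart $U\subset X$ containing $x$, an integer $r\ge0$ and $f_1,\dots,f_d\in\cO^r(U)$ such that
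\begin{equation}\label{e.alg}
f_1(x)=\dots=f_d(x)=0,\qquad \det\big(\partial_{rj}f_l\big)_{j,l}(x)\neq0 .
\end{equation}
The determinant is only required to be non-zero in $K_\kappa$. Its non-vanishing says that the $df_l$ are independent on the fiber of $J^rX\to J^{r-1}X$, so it does not depend on the coordinates. The condition depends only on the image of $x$ in $\bX$. Replacing each $f_l$ by $\phi(f_l)$ replaces $r$ by $r+1$. It follows that a pair of $\delta$-algebraic points is a $\delta$-algebraic point of the product.

\begin{remark}\label{r.generize}
Suppose that $f_1,\dots,f_d$ vanish on an irreducible closed subset $V$ and that \eqref{e.alg} holds at some point of $V$. Then it holds at the generic point of $V$, by Lemma \ref{l.closed}.
\end{remark}

\begin{lemma}\label{l.descent}
Let $U$ be a chart and let $S\subset\bU$ be non-empty. Suppose that, for all $n$ and $j$, if $f\in\cO^n(U)_K$ vanishes on $S$ then so does $\partial_{nj}f$. Then no non-zero $\delta$-function on $U$ vanishes on $S$.
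\end{lemma}
\begin{proof}
Let $f\in\cO^n(U)$ vanish on $S$. We use induction on $n$. If $n=0$, the Taylor series of $f$ at a geometric point of $S$ is zero. Hence $f=0$, because $\cO(U_{R_\kappa})_K$ is a Noetherian domain. If $n\geq1$, write $f=\sum f_\alpha (t^{(n)})^\alpha$ with $f_\alpha\in\cO^{n-1}(U)$, using \eqref{e.chart}. For a geometric point $x$ of $S$, the restricted series $\sum f_\alpha(x)Y^\alpha$ vanishes with all its derivatives at $Y=t^{(n)}(x)$, so it is zero. Thus all $f_\alpha$ vanish on $S$, and they are zero by induction.
\end{proof}

\begin{example}\label{ex.alg}
i) If $d=1$, a point of a chart at which some non-zero $\delta$-function vanishes is $\delta$-algebraic. Indeed, otherwise Lemma \ref{l.descent} applies to that point. Hence a point of affine space is $\delta$-algebraic if each of its coordinates satisfies a non-zero equation in one unknown.

ii) Suppose that $X$ carries a lift of Frobenius. The points which are compatible with it are the solutions of equations $\delta t_j=g_j$ with $g_j\in\cO(U)$, so they are $\delta$-algebraic. Teichm\"uller points and Serre--Tate canonical lifts are of this kind.
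\end{example}

\section{Rigidity}

\subsection{Isocrystals}
An \emph{isocrystal} over $K_\kappa$ is a finite dimensional $K_\kappa$-vector space with a bijective $\phi$-semilinear endomorphism, again denoted by $\phi$. We recall the Dieudonn\'e--Manin theorem \cite[\S 3]{kot}. The category of isocrystals is semisimple, and its simple objects are the modules $K_\kappa[\phi]/K_\kappa[\phi](\phi^h-\pi^e)$ with $h\ge1$ and $(h,e)=1$.

\begin{lemma}\label{l.dm}
Let $k_1\subset k'$ and let $M$ be an isocrystal over $K_{k_1}$. Then every $\phi$-stable $K_{k'}$-subspace of $M\otimes K_{k'}$ is defined over $K_{k_1}$.
\end{lemma}
\begin{proof}
The space of $\phi$-invariants of a simple isocrystal is $\cO[1/\pi]$ if $e=0$ and is zero otherwise. So the invariants of an isocrystal do not change when scalars are extended to $K_{k'}$. Applying this to $M^\vee\otimes M$, we see that every endomorphism of the isocrystal $M\otimes K_{k'}$ is defined over $K_{k_1}$. A $\phi$-stable subspace is a subobject, and by semisimplicity it is the image of an endomorphism.
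\end{proof}

\subsection{The local ring of a $\delta$-algebraic point}\label{s.local}
Let $x\in\bX(k_1)$ be $\delta$-algebraic over $R$, and choose $U$, $r$, $f_l$ as in \eqref{e.alg}. Let $I\subset\cO^\infty(U)_K$ be the ideal of all $\delta$-functions \emph{with coefficients in $K$} which vanish at $x$. It is prime and $\phi$-stable. Let $P$ be the ring of Taylor series at $x$, with coefficients in $K_{k_1}$, and put
\[
B=P/IP .
\]

The endomorphism $\phi$ of $B$ need not be visibly bijective. The next proposition shows that it becomes so after finitely many steps.

\begin{proposition}\label{p.local}
There are finite families $u$ and $v$ among the $T_{ij}$, and an integer $s\geq0$, with the following properties.
\begin{itemize}
\item[i)] $B=K_{k_1}[[u,v]]$.
\item[ii)] The subring $B_0=K_{k_1}[[u]]$ satisfies $\phi(B_0)\subset B_0$ and $\phi^s(B)\subset B_0$.
\item[iii)] Let $\fn_0$ be the maximal ideal of $B_0$. Then $\phi$ is bijective on $B_0/\fn_0^N$ for every $N$.
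\end{itemize}
The same $u$, $v$, $s$ serve for every algebraically closed extension of $k_1$.
\end{proposition}
\begin{proof}
By \eqref{e.alg} and the formal implicit function theorem, the equations $\phi^i(f_l)=0$, $1\le l\le d$, express the $T_{r+i,j}$ as power series in the variables of lower order. Hence $B$ is a quotient of $P_{r-1}$, where $P_{-1}=K_{k_1}$. In particular $B$ is a complete Noetherian local ring. Let $\fn$ be its maximal ideal. The endomorphism $\phi$ of $B$ is local, hence continuous.

Let $L$ be the fraction field of $\cO^\infty(U)_K/I$. An element of $\cO^\infty(U)_K$ which is not in $I$ has a Taylor series with non-zero constant term, so it is a unit in $B$. Therefore Taylor expansion induces a ring homomorphism $L\to B$. For $f\in I$ write $df=\sum\partial_{ij}f\,dT_{ij}$, and consider the $L$-vector space
\[
\Omega=\Big(\bigoplus_{i,j}L\,dT_{ij}\Big)\Big/\sum_{f\in I}L\,df .
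\]
It is finite dimensional by \eqref{e.alg}. The usual differential of $P$ induces a $K_{k_1}$-derivation $d\colon B\to B\otimes_L\Omega$. Its target is a free $B$-module of finite rank, so $d$ is continuous and obeys the chain rule. Taking linear parts of Taylor series gives $\fn/\fn^2=(B/\fn)\otimes_L\Omega$.

Let $\Omega_m\subset\Omega$ be spanned by the $dT_{ij}$ with $i\ge m$. These subspaces decrease, so we can choose $s$ with $\Omega_s=\Omega_{s+1}$. Choose $u$ among the $T_{ij}$ with $i\ge s$ so that $du$ is a basis of $\Omega_s$. Then choose $v$ among all the $T_{ij}$ so that $(du,dv)$ is a basis of $\Omega$. These choices do not involve $k_1$.

The map $K_{k_1}[[u,v]]\to B$ is surjective, because $(u,v)$ spans $\fn/\fn^2$. If $a$ is in its kernel, then $da=0$ in the free module $B\otimes_L\Omega$, so all partial derivatives of $a$ are in the kernel. In characteristic zero, a proper ideal of a power series ring which is stable under all partial derivatives is zero. This proves i).

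For $i\geq s$ the differential $dT_{ij}$ is a combination of the $du$. So the partial derivatives of $T_{ij}\in K_{k_1}[[u,v]]$ with respect to $v$ vanish, and $T_{ij}\in B_0$. The members of $\phi(u)$, $\phi^s(u)$ and $\phi^s(v)$ are all of this form, and ii) follows.

For $i>s$ we have $T_{ij}=\phi(T_{i-1,j})\in\phi(B_0)$. These elements span $\fn_0/\fn_0^2$, since $\Omega_{s+1}=\Omega_s$. As $\phi$ is bijective on $K_{k_1}$, the image of $\phi$ in $B_0/\fn_0^N$ is a $K_{k_1}$-subalgebra, and so it is everything. A surjective semilinear endomorphism of a finite dimensional space is bijective. This proves iii).
\end{proof}

\subsection{Fields of definition}
We keep the point $x\in\bX(k_1)$ of \S\ref{s.local}.

\begin{proposition}\label{p.rigid}
Let $k'\supset k_1$ and let $V\subset\bX_{k'}$ be an irreducible closed subset. Assume that $x\in V$ and that the image of $V$ in $\bX$ lies in the closure of the image of $x$. Then every $\delta$-function on a neighborhood of $x$ in $X_{R_{k'}}$ which vanishes on $V$ also vanishes on $V^{k_1}$.
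\end{proposition}
\begin{proof}
We proceed in three steps. Let $P'$, $B'$, $B_0'$ be the rings of \S\ref{s.local} formed over $k'$.

\emph{Step 1.} Let $\fp(V)$ be the ideal of those germs of $\delta$-functions, defined on neighborhoods of $x$ in $X_{R_{k'}}$, which vanish on $V$. By Lemma \ref{l.closed} it is the kernel of evaluation at a geometric generic point of $V$. Hence it is prime, and
\begin{equation}\label{e.reflexive}
h\in\fp(V)\iff\phi(h)\in\fp(V).
\end{equation}
Our assumptions say that the elements of $\fp(V)$ vanish at $x$, and they imply $I\subset\fp(V)$. Let $\fa(V)\subset B'$ be the ideal generated by the Taylor series of the elements of $\fp(V)$. It is $\phi$-stable. We claim that for a germ $h$,
\begin{equation}\label{e.krull}
h\in\fp(V)\iff\text{the image of $h$ in $B'$ lies in }\fa(V).
\end{equation}
Suppose that the right side holds. Then the Taylor series of $h$ lies in $\fp(V)P'$, because $I\subset\fp(V)$. So there are an integer $n$, an affine neighborhood $U'$ of $x$ and $g_1,\dots,g_m\in\fp(V)$ such that $h$ and the $g_l$ belong to $\cO^n(U')_K$ and $h\in(g_1,\dots,g_m)P'_n$. The completion of a Noetherian local ring is faithfully flat. Hence $ah\in(g_1,\dots,g_m)\cO^n(U')_K$ for some $a$ with $a(x)\ne0$. Then $a\notin\fp(V)$, and so $h\in\fp(V)$.

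\emph{Step 2.} Let $\sigma$ be an automorphism of $k'$ over $k_1$. It acts on $X_{R_{k'}}$, fixing $x$, and it acts on $B'=K_{k'}[[u,v]]$ through the coefficients. The set $\sigma V$ satisfies the same assumptions as $V$, and $\fa(\sigma V)=\sigma\fa(V)$. We show that
\begin{equation}\label{e.sigma}
\fp(V)\subset\fp(\sigma V).
\end{equation}
The ideal $\fa_0=\fa(V)\cap B_0'$ of $B_0'$ is $\phi$-stable. By Proposition \ref{p.local}, $B_0/\fn_0^N$ is an isocrystal over $K_{k_1}$. By Lemma \ref{l.dm}, the image of $\fa_0$ in $(B_0/\fn_0^N)\otimes K_{k'}$ is stable under $\sigma$. This holds for all $N$, and ideals of $B_0'$ are closed, so $\sigma\fa_0=\fa_0$. Now let $h\in\fp(V)$. The image of $\phi^s(h)$ in $B'$ lies in
\[
\fa_0=\sigma\fa_0\subset\fa(\sigma V).
\]
By \eqref{e.krull} and \eqref{e.reflexive} for $\sigma V$ we get $h\in\fp(\sigma V)$.

\emph{Step 3.} The ring $k'\otimes_{k_1}k'$ is a domain. Let $k''$ be an algebraic closure of its fraction field, regarded as an extension of $k'$ through the first factor. Let $\sigma$ be an automorphism of $k''$ which exchanges the two factors. Let $h\in\fp(V)$. Then $h$ vanishes on $V_{k''}$. By \eqref{e.sigma}, applied over $k''$, it vanishes on $\sigma(V_{k''})$.

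It remains to see that the generic point of $\sigma(V_{k''})$ maps to the generic point of $V^{k_1}$ in $\bX_{k'}$. Let $C$ be the coordinate ring of $V\cap\bU_{k'}$, and let $C_1\subset C$ be the image of $\cO(\bU_{k_1})$. Over $\bU$, the coordinate rings of $V^{k_1}$ and of $\sigma(V_{k''})$ are the two ends of the chain
\[
C_1\otimes_{k_1}k'\subset C\otimes_{k_1}k'\subset C\otimes_{k',\sigma}k''.
\]
Both maps are injective, and we are done.
\end{proof}

For a geometric point $x\in\bX(\kappa)$, let $k_x\subset\kappa$ be the algebraic closure of the residue field of the image of $x$ in $\bX$. Thus $x\in\bX(k_x)$.

\begin{theorem}\label{t.main}
Let $X$ be a smooth formal scheme over $R$, let $k'\supset k$, and let $V\subset\bX_{k'}$ be a $\delta$-variety. Let $x\in V(\kappa)$ be a geometric generic point of $V$. If $x$ is $\delta$-algebraic over $R$, then $k_V\subset k_x$.
\end{theorem}
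\begin{proof}
Let $Z$ be a $\delta$-closed subset of which $V$ is a component. The set $V_\kappa$ contains $x$, and its image in $\bX$ lies in the closure of the image of $x$. Put $V'=(V_\kappa)^{k_x}$. By Proposition \ref{p.rigid} with $k_1=k_x$, the equations of $Z$ near $x$ vanish on $V'$. As $V'$ is irreducible and $Z$ is closed, we get $V'\subset Z_\kappa$. The closure of the image of $V'$ in $\bX_{k'}$ is therefore an irreducible subset of $Z$ containing $V$. So it equals $V$, and $V'=V_\kappa$. Hence $V_\kappa$ is defined over $k_x$.
\end{proof}

Let $\dim V$ denote the transcendence degree of the function field of $V$ over its ground field. One may think of $V$ as the generic member of a family with $\trdeg(k_V/k)$ parameters, which sweeps out $V^k$.

\begin{corollary}\label{c.dim}
Under the hypotheses of Theorem \ref{t.main},
\[
\trdeg(k_V/k)+\dim V=\dim V^k .
\]
\end{corollary}
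\begin{proof}
We have $k\subset k_V\subset k_x$, with $\trdeg(k_x/k_V)=\dim V$ and $\trdeg(k_x/k)=\dim V^k$.
\end{proof}

For instance, a two dimensional $\delta$-algebraic variety contains no family of one dimensional $\delta$-varieties with two effective parameters.

\begin{remark}
i) The theorem is false in equal characteristic. If $R=k[[\pi]]$, the solutions of $\delta x=0$ form the field $k$, and the lines in $k^2$ are $\delta$-varieties depending on two parameters. The same example arises from the constants of a derivation.

ii) The point $x$ has to be generic. For $c\in k'$, the Teichm\"uller points $([a],[ca])$ form a $\delta$-variety in the plane, and all of these pass through the origin.
\end{remark}

\section{$\delta$-algebraic groups}

\subsection{Cosets and commutativity}
Let $G$ be a smooth formal group scheme over $R$. Then the $G_n$ are smooth algebraic groups over $k$, and $\bG$ is their limit. Every closed subset $V\subset\bG$ is the limit of the closures $V_n$ of its images in the $G_n$.

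Let $H\subset\bG$ be a closed subgroup, for example the closure of a subgroup of $G(R)$. The $H_n$ are algebraic groups and the maps $H_{n+1}\to H_n$ are dominant homomorphisms, hence surjective. So $H(k)\to H_n(k)$ is surjective and $H(k)$ is dense in $H$. The identity components $H_n^0$ also form a surjective system. Their limit $H^0$ is an irreducible closed normal subgroup of $H$. We call an irreducible closed subgroup \emph{$\delta$-algebraic} if its generic point is $\delta$-algebraic over $R$.

\begin{theorem}\label{t.group}
Let $H\subset\bG$ be an irreducible closed $\delta$-algebraic subgroup.
\begin{itemize}
\item[i)] Let $U\subset G$ be open and let $Z\subset\bU$ be $\delta$-closed. Then every irreducible component of $Z\cap H$ has the form $\bU\cap aH'$, with $a\in H(k)$ and $H'\subset H$ an irreducible closed subgroup.
\item[ii)] The group $H$ is commutative.
\end{itemize}
\end{theorem}
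\begin{proof}
i) Let $V\subset H$ be the closure of a component of $Z\cap H$, and let $Y$ be the closure of $V^{-1}V$. Choose a geometric generic point $g\in H(k_1)$ of $H$, and then a geometric generic point $b\in V(k')$ of $V_{k_1}$. The set
\[
V'=gb^{-1}V_{k'}
\]
is irreducible, contains $g$ and lies in $H_{k'}$. So Proposition \ref{p.rigid} applies to it with $x=g$. A generic point of $V'$ is $gb^{-1}b'$, where $(b,b')$ is generic in $(V\times V)_{k_1}$. Hence $(V')^{k_1}=gY_{k'}$.

Translate the equations of $Z$ near $b$ by $gb^{-1}\in G(R_{k'})$. We obtain $\delta$-functions near $g$ which vanish on $V'$, and hence on $gY_{k'}$. Translating back, we find that the generic point of $bY_{k'}$ lies in $Z_{k'}$. Its image in $\bG$ is the generic point of the closure of $VV^{-1}V$. That closure is irreducible, lies in $H$ and contains $V$. By the maximality of $V$ we get $VV^{-1}V\subset V$.

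It follows that each $V_n$ is a coset of a connected subgroup of $G_n$. The maps $V_{n+1}\to V_n$ are then surjective, so $V$ has a $k$-point $a$. The set $H'=a^{-1}V$ is a subgroup.

ii) Choose a geometric generic point $(g_1,g_2)$ of $H\times H$ with values in $k_1$. It is $\delta$-algebraic. Choose a geometric generic point $c\in H(k')$ of $H_{k_1}$ and put
\[
V'=\{(g_1h,\ g_2chc^{-1}):h\in H_{k'}\}.
\]
Again Proposition \ref{p.rigid} applies. The set $V'$ lies on the graph of the automorphism $y\mapsto g_2cg_1^{-1}yc^{-1}$ of the formal scheme $G_{R_{k'}}$. This graph is defined by $\delta$-functions of order zero, so $(V')^{k_1}$ lies on it too. But $(V')^{k_1}$ contains $(g_1h,g_2c'hc'^{-1})$ for all geometric points $h$ and $c'$ of $H$. Taking $c'=1$ gives $h=chc^{-1}$ for all $h$. Since $c$ is generic, $H$ is commutative.
\end{proof}

\subsection{Simple groups}
Cassidy \cite{cas} showed that a proper Zariski dense differential algebraic subgroup of a simple group is conjugate to the group of constant points. In the arithmetic setting the equation $\phi(g)=g$ defines a compact subgroup, namely $G(\cO)$, when $G$ is defined over $\cO$. We show that compactness always holds.

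We use the ghost components of Witt vectors. They give homomorphisms $w_i\colon J^nG\to G^{\phi^i}$ for $i\le n$, under which the coordinates $t$ pull back to $\phi^i(t)$.

\begin{theorem}\label{t.simple}
Let $G$ be a smooth affine group scheme over $R$ whose generic fiber is connected and has a simple Lie algebra. Let $\Gamma\subset G(R)$ be a subgroup which is Zariski dense in $G_K$. Let $U$ be a chart at the identity of the $\pi$-adic completion of $G$, and suppose that some non-zero $\delta$-function on $U$ vanishes on $\Gamma\cap U(R)$. Then the $\pi$-adic closure of $\Gamma$ is compact.
\end{theorem}
\begin{proof}
Let $H$ be the closure of $\Gamma$ in $\bG$. We first show that $H^0$ is $\delta$-algebraic. Let $\fg_n$ be the Lie algebra of the generic fiber of $\ker(J^nG\to J^{n-1}G)$, where $J^{-1}G$ is trivial. It is spanned by the $\partial_{nj}$ at the identity, and $w_n$ identifies it with the Lie algebra of $G_K^{\phi^n}$. Consider the germs at the identity of $\delta$-functions of order at most $n$ which vanish on $H^0$. Let $\fh_n\subset\fg_n$ be the common kernel of their differentials.

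Conjugation by $\gamma\in\Gamma$ preserves $H^0$, and it acts on $\fg_n$ through $\phi^n(\gamma)$. By Zariski density $\fh_n$ is an ideal, so it is $0$ or $\fg_n$. Suppose that $\fh_n=\fg_n$ for all $n$, and let $f\in\cO^n(U)_K$ vanish on $H^0$. Translating by a point $y\in H^0(k)\cap U(R)$, we see that $\partial_{nj}f(y)=0$. Such points are dense, so $\partial_{nj}f$ vanishes on $H^0$. By Lemma \ref{l.descent} no non-zero $\delta$-function on $U$ vanishes on $H^0$, contrary to our hypothesis. Hence $\fh_n=0$ for some $n$, and $H^0$ is $\delta$-algebraic by Remark \ref{r.generize}.

By Theorem \ref{t.group}, $H^0(k)$ is a commutative subgroup of $G(R)$. It is normalized by $\Gamma$, so its Zariski closure is a commutative normal subgroup of $G_K$, and is therefore finite. As $H^0$ is irreducible and $H^0(k)$ is dense in it, $H^0$ is trivial. So each $H_n$ is finite. By \eqref{e.points} the image of $\Gamma$ in $G(R/\pi^{n+1})$ is finite for all $n$, which is the assertion.
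\end{proof}

\section{Torsion points}

In this section $G$ is a \emph{semi-abelian formal scheme} of relative dimension $d$ over $R$, that is, a commutative extension
\[
0\to S\to G\to A\to0
\]
of a formal abelian scheme $A$ by a formal torus $S$. The torus is split, since $k$ is algebraically closed. Completions of abelian schemes, of tori, and of identity components of semistable N\'eron models are examples.

\subsection{Manin kernels}
The following lemma is Buium's construction of $\delta$-characters \cite{bui95}; see also \cite{BoSa}. We include the proof, because we need it for semi-abelian groups and with no condition on $p$ or on the ramification.

\begin{lemma}\label{l.char}
There are $r\ge1$ and homomorphisms $\psi_1,\dots,\psi_d\colon J^rG\to\widehat{\mathbb G}_a$ such that $\det(\partial_{rj}\psi_l)$ is non-zero at the origin.
\end{lemma}
\begin{proof}
Choose coordinates $t$ which vanish at the origin. By \eqref{e.chart}, the kernel of $J^nG\to G$ is $N^n=\Spf R\langle t',\dots,t^{(n)}\rangle$. For $i\geq1$ the functions $\phi^i(t)$ are divisible by $\pi$ on $N^n$. Let $\lambda=(\lambda_1,\dots,\lambda_d)$, with $\lambda_l=t_l+\cdots$, be the logarithm of the formal group law of $G$. Its partial derivatives have integral coefficients, so the coefficients of $\lambda(\pi t)$ tend to zero. Hence
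\[
\chi_{il}=\lambda_l^{\phi^i}(\phi^i(t))\in\cO(N^n)_K,\qquad 1\le i\le n,
\]
are additive functions on $N^n$.

The Teichm\"uller map gives a homomorphism $S\to J^nS$ which is a section of the projection. So the kernel of $J^nG\to A$ is $S\times N^n$. We extend the $\chi_{il}$ to it by letting them vanish on $S$. The map $J^nG\to A$ is a torsor under $S\times N^n$ which is locally trivial in the Zariski topology. Pushing it out along a linear combination $\chi$ of the $\chi_{il}$ gives a class $c(\chi)\in H^1(A,\cO_A)_K$. This class is linear in $\chi$, and $c(\chi_{il})$ does not depend on $n\ge i$.

Since $H^1(A,\cO_A)_K$ is finite dimensional, there is an $r$ such that each $c(\chi_{rl})$ is a combination of the $c(\chi_{ij})$ with $i<r$. Subtracting that combination from $\chi_{rl}$ and multiplying by a large power $\pi^m$, we obtain an additive function $\chi_l$ which is integral and has trivial class in $H^1(A,\cO_A)$. So there is a function $\psi_l$ on $J^rG$ with $\psi_l(0)=0$ and
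\[
\psi_l(y+z)=\psi_l(y)+\chi_l(z)\qquad\text{for } z\in S\times N^r .
\]
The function $\psi_l(y+y')-\psi_l(y)-\psi_l(y')$ descends to $A\times A$. It is therefore constant, and hence zero. Finally $\psi_l$ restricts to $\chi_l$ on $N^r$, so the matrix $(\partial_{rj}\psi_l)$ at the origin is $\pi^m$ times the identity.
\end{proof}

The kernel of $G_n(k)\to\ov G(k)$ is killed by $p^n$. Hence reduction identifies the prime-to-$p$ torsion subgroups of $G(R)$, of $G_n(k)$ and of $\ov G(k)$. For a semi-abelian subvariety $Q\subset\ov G$, let $Q^\sharp\subset\bG$ be the closure of the group of prime-to-$p$ torsion points of $G(R)$ which reduce into $Q$. We write $G^\sharp$ for $\ov G^{\,\sharp}$. It is the arithmetic counterpart of the Manin kernel. A \emph{torsion coset} is a set $a+Q^\sharp$, where $a\in G(R)$ is a torsion point.

\begin{lemma}\label{l.kernel}
Let $Q'\subset Q$ be semi-abelian subvarieties of $\ov G$.
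\begin{itemize}
\item[i)] $Q^\sharp$ is an irreducible $\delta$-algebraic subgroup. Each $Q^\sharp_n$ is a semi-abelian variety and $Q_n^\sharp\to Q$ is an isogeny. In particular $Q^\sharp\to Q$ is integral and surjective.
\item[ii)] Every irreducible closed subgroup $H\subset G^\sharp$ equals $H_0^\sharp$.
\item[iii)] The torsion points of $Q^\sharp(k)$ which reduce into $Q'$ lie in finitely many cosets of $Q'^\sharp$.
\item[iv)] The torsion points of $G(R)$ lie in finitely many cosets of $G^\sharp$.
\end{itemize}
\end{lemma}
\begin{proof}
i) The prime-to-$p$ torsion subgroup of $Q(k)$ is divisible and Zariski dense in $Q$. So $Q_n^\sharp$ has a dense divisible subgroup. Hence it is connected, and multiplication by $p$ on it is surjective, with finite kernel. Such a commutative group contains no additive subgroup, so it is semi-abelian. The map $Q_n^\sharp\to Q$ is surjective. Its kernel on $k$-points is killed by $p^n$, so it is finite. The functions $\psi_l$ of Lemma \ref{l.char} vanish at torsion points, because $R$ is torsion free, and hence on $Q^\sharp$. So $Q^\sharp$ is $\delta$-algebraic by Remark \ref{r.generize}.

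ii) The group $H_n$ is semi-abelian, so it is the closure of its prime-to-$p$ torsion. The map $H_n(k)\to H_0(k)$ is surjective and its kernel is killed by $p^n$. So that torsion subgroup consists of all prime-to-$p$ torsion points of $G_n(k)$ above $H_0$.

iii) The kernel $D$ of $Q^\sharp(k)\to Q(k)$ is a limit of finite $p$-subgroups of semi-abelian varieties of dimension at most $d$. Each of them is generated by $d$ elements, so $D$ is a finitely generated $\Z_p$-module. The preimage of $Q'(k)$ in $Q^\sharp(k)$ is $Q'^\sharp(k)+D$. Its quotient by $Q'^\sharp(k)$ is a quotient of $D$ by a closed subgroup, and so has finite torsion.

iv) We have $p^nG_n(k)\subset G_n^\sharp(k)$, since $G_n^\sharp\to\ov G$ is surjective. So every divisible subgroup of $G(R)$ lies in $G^\sharp(k)$. The group $G(R)[p]$ is finite. Hence the $p$-primary torsion of $G(R)$ is the sum of a divisible group and a finite group.
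\end{proof}

\subsection{The Manin--Mumford theorem}

\begin{theorem}\label{t.mm}
Let $G$ be a semi-abelian formal scheme over $R$, let $U\subset G$ be an affine open, and let $F\subset\cO^\infty(U)$ be any set of $\delta$-functions. There are finitely many torsion cosets $C_1,\dots,C_N$ and an integer $m$ such that:
\begin{itemize}
\item[i)] every $f\in F$ vanishes on every $C_i$;
\item[ii)] every torsion point $y\in U(R)$ with $f(y)\equiv0\bmod\pi^m$ for all $f\in F$ lies in some $C_i$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $Z_m\subset\bU$ be the closed set on which all $f\in F$ are divisible by $\pi^m$, and let $Z=\bigcap Z_m$. By Lemma \ref{l.kernel} iv) it suffices to treat the torsion points in one torsion coset $C=a+Q^\sharp$. We use induction on $\dim Q$. If $C\cap\bU\subset Z$ we take $C$ itself. So assume that this is not the case.

The map $\red\colon C\cap\bU\to(\red(a)+Q)\cap\ov U$ is integral. Hence the sets $\red(Z_m\cap C)$ are closed. They decrease, so they are independent of $m$ for large $m$; compare \cite{buiT}. The fibers of $\red$ are quasi-compact, so this stable value is $\red(Z\cap C)$. The only point of $C$ above the generic point of $\red(a)+Q$ is the generic point of $C$, which is not in $Z$. So $\red(Z\cap C)$ has dimension less than $\dim Q$. In particular it is empty if $Q=0$.

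Let $Y$ be one of the finitely many irreducible components of $\red(Z\cap C)$. Its generic point lies in the image of a component of $Z\cap C$. By Theorem \ref{t.group}, applied to $Q^\sharp$ and $Z-a$, this component has the form $\bU\cap(b+H')$. Its image is $\ov U\cap(\red(b)+Q')$, where $Q'=H_0'$ is a semi-abelian subvariety of $Q$. This image is an irreducible closed subset of $\red(Z\cap C)$ containing $Y$. So it equals $Y$, and $\dim Q'<\dim Q$.

By Lemma \ref{l.kernel} iii), the torsion points of $C$ above $\red(b)+Q'$ lie in finitely many torsion cosets of $Q'^\sharp$. Thus, for large $m$, the torsion points of $Z_m\cap C$ lie in finitely many torsion cosets of smaller dimension. We conclude by induction.
\end{proof}

The next corollary says that the torsion points above a subvariety which generates the special fiber satisfy only those equations which hold on the whole Manin kernel. It applies, for instance, to a curve in its Jacobian over $k$, or to any curve in a simple abelian variety.

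\begin{corollary}
Let $Y\subset\ov G$ be an irreducible closed subvariety which lies in no coset of a proper semi-abelian subvariety. Suppose that $f\in\cO^\infty(U)$ vanishes on a set of prime-to-$p$ torsion points of $U(R)$ whose reductions form a dense subset of $Y$. Then $f$ vanishes on $G^\sharp$.
\end{corollary}
\begin{proof}
One of the cosets $a+Q^\sharp$ of Theorem \ref{t.mm} contains a part of the given set whose reductions are still dense in $Y$. Then $Q=\ov G$. The coset contains a prime-to-$p$ torsion point, so it is $G^\sharp$.
\end{proof}

\begin{example}
Let $\cO=\Z_p$ and let $E$ be an elliptic curve over $\Z_p$ without complex multiplication. The equation $y=\phi(x)$ defines a $\delta$-closed subset of order one for $G=E\times E$. Its prime-to-$p$ torsion points are those of $Q^\sharp$, where $Q$ is the graph of the Frobenius endomorphism of $\ov E$. This subvariety does not lift to an abelian subscheme of $E\times E$. So Theorem \ref{t.mm} cannot be stated in terms of subgroups of the generic fiber.
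\end{example}

We finish with a statement of Mordell--Lang type. For algebraic subvarieties, results of this kind go back to Raynaud \cite{ray2} and Buium \cite{bui96}. The hypothesis on $\Gamma$ holds for all groups of finite rank.

\begin{corollary}
Let $\Gamma\subset G(R)$ be a subgroup with $\Gamma/p\Gamma$ finite. Let $Z\subset\bU$ be a $\delta$-closed subset which contains no non-empty set $\bU\cap(b+Q^\sharp)$ with $b\in G(R)$ and $Q\ne0$. Then $\Gamma\cap Z$ has finite image in $G(R/\pi^{n+1})$ for every $n$.
\end{corollary}
\begin{proof}
Let $H$ be the closure of $\Gamma+G^\sharp(k)$ in $\bG$. The group $G_n(k)/G_n^\sharp(k)$ is killed by $p^n$, so the image of $\Gamma$ in it is finite. Hence $H_n$ is a finite union of cosets of $G_n^\sharp$. It follows that the maps $H\to H_n$ are integral, and that every irreducible subset of $H$ lies in a coset of $G^\sharp$ through a $k$-point. By Theorem \ref{t.group}, Lemma \ref{l.kernel} ii) and the hypothesis, every component of $Z\cap H$ is a $k$-point. So the image of $Z\cap H$ is a closed subset of $H_n\cap U_n$ which consists of closed points. It is therefore finite.
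\end{proof}

\end{document}
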